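# A Verma–Pearl theorem for nested Markov models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nested Markov model of an acyclic directed mixed graph (ADMG) encodes all equality constraints of a discrete causal model with hidden variables, including the Verma constraints. We settle the problem of deciding when two ADMGs have the same nested Markov model. Every ADMG has an explicit reduced form, and two ADMGs are equivalent exactly when their reduced forms have the same adjacencies, bidirected edges and suitably defined v-structures. This gives a transformational characterization and a deterministic $O(n^5)$ equivalence test. It also confirms the class count conjectured for four vertices by Shpitser, Richardson, Robins and Evans.

## 1. The problem and the result

Margins of DAG models satisfy equality constraints that are not conditional independences [14, 15]. The nested Markov model [7, 11] collects these constraints, and Evans [5] proved that for discrete variables there are no others. Nested Markov equivalence therefore determines which causal structures can be distinguished by equality constraints.

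### Previous results

For conditional independence alone, equivalence is well understood. Verma and Pearl [15] and Chickering [3] characterized it for DAGs. Ali, Richardson and Spirtes [1], Zhang and Spirtes [16], and Hu and Evans [8] did so for ancestral graphs.

For nested models, the problem is raised in [13, §8] and stated as open in [4, §6]. The best results I know are the following.

- Shpitser, Richardson, Robins and Evans [13] conjectured the equivalence classes on four vertices, on experimental evidence.
- Shpitser, Evans and Richardson [12] showed that every ADMG is equivalent to its maximal arid projection. Equality of projections is sufficient for equivalence, but not necessary.
- Van Ommen [10] gave a randomized polynomial-time test for algebraic equivalence of bow-free linear models. For nested equivalence this yields a necessary condition.

To my knowledge, neither a complete graphical criterion nor a polynomial-time test was known.

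### Definitions

An ADMG on a set $V$ of $n$ vertices has directed and bidirected edges and no directed cycle. A *bow* is a pair of vertices joined by both kinds of edge. Write $\mathrm{pa}(j)$ for the parents of $j$, $\mathrm{sib}(j)$ for its *siblings* (bidirected neighbours), and $\mathrm{in}(j)=\mathrm{pa}(j)\cup\mathrm{sib}(j)$. These extend to sets by taking unions. Every vertex is its own ancestor and descendant.

For $D\subseteq V$, put
$$D^+=D\cup \mathrm{pa}(D),\qquad s(D)=D\setminus \mathrm{pa}(D).$$
The elements of $s(D)$ are the *sinks* of $D$. Throughout, *connected* means nonempty and connected by bidirected edges inside the set, and *components* are taken in this sense. Two connected sets *touch* if their union is connected.

A connected set $D$ *carries* $A$ if $s(D)\subseteq A\subseteq D^+$. Let $\mathcal S(G)$ be the family of sets that have a carrier in $G$. It is the nested analogue of the parametrizing sets of [8]. Adding edges can only enlarge it.

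The *maximal arid projection* $G^\dagger$ of [12] is obtained in three steps.

- **(P1)** Add $a\to b$ whenever some connected $D$ in $G$ has $s(D)=\{b\}$ and $a\in\mathrm{pa}(D)$.
- **(P2)** Add $a\leftrightarrow b$ whenever some connected $D\ni a,b$ in $G$ has $s(D)\subseteq\{a,b\}$.
- **(P3)** Delete the bidirected edge of every bow.

A *module of $j$* is a set $T\subseteq\mathrm{in}(j)$ such that
$$\mathrm{pa}(T)\subseteq T\cup\mathrm{pa}(j),\qquad \mathrm{sib}(T)\subseteq T\cup\{j\}\cup\mathrm{sib}(j).$$
A *reduction* chooses a module $T$ of some vertex $j$ that contains a sibling of $j$, and replaces every $t\leftrightarrow j$ with $t\in T$ by $t\to j$. A graph with no available reduction is *reduced*. A *reduced form* $G^\circ$ is obtained from $G^\dagger$ by making reductions, in any order, until none is available.

A *v-structure* is a configuration of one of two types:

- $a\to b\leftarrow c$, with no **directed** edge between $a$ and $c$;
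- $a\to b\leftrightarrow c$, with no **bidirected** edge between $a$ and $c$.

An edge $a\to b$ is *covered* if $\mathrm{pa}(b)=\mathrm{pa}(a)\cup\{a\}$ and $\mathrm{sib}(a)=\mathrm{sib}(b)$.

### Main theorem

Fix a finite state space with at least two states for each variable. Let $\mathcal N(G)$ be the set of strictly positive distributions in the nested Markov model of $G$. Its definition is recalled in Section 2.

**Theorem 1.** *Let $G,H$ be ADMGs on $V$, with any reduced forms $G^\circ,H^\circ$. The following are equivalent.*

*(a) $\mathcal N(G)=\mathcal N(H)$.*

*(b) $G^\circ$ and $H^\circ$ have the same adjacencies, the same bidirected edges and the same v-structures.*

*(c) $G^\circ$ can be turned into $H^\circ$ by successive reversals of covered edges.*

*(d) $G$ can be turned into $H$ by inserting and deleting single edges, through ADMGs that all have the same family $\mathcal S$.*

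*In particular, equivalence does not depend on the state spaces. It can be decided deterministically in time $O(n^5)$.*

For DAGs, (b) and (c) are the theorems of Verma–Pearl and Chickering. Section 7 extends the result to general state spaces with densities bounded away from zero and infinity. We make no claim about inequality constraints, or about equivalence within the linear Gaussian family.

### Method

The approach comes from the work of Boege, Kubjas, Misra and Solus on colored Gaussian DAGs [2]. They observe that a rationally parametrized model with globally, rationally identifiable parameters is cut out by equations read off from the identification map. Two models can then be compared by substituting the parametrization of one into the equations of the other. They prove structural identifiability by combining such equations with an induction that removes common sinks.

We construct these equations for nested models and expand them to second order at a product distribution. This gives two combinatorial invariants, which suffice to match equivalent graphs one sink at a time.

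## 2. Parametrization and equations

Fix a strictly positive product distribution $\mu=\bigotimes_v\mu_v$, and identify distributions with their densities relative to $\mu$. Let $E_v$ denote averaging over $x_v$ with respect to $\mu_v$.

A set is *reachable* if it arises from $V$ by repeatedly deleting a sink or passing to a component. A connected reachable set is *intrinsic*. A positive function $p$ lies in $\mathcal N(G)$ if there are functions $Q_R$, for reachable $R$, with $Q_V=p$, $Q_\emptyset=1$, and:

- **(N1)** $Q_R$ depends only on $x_{R^+}$;
- **(N2)** $Q_R$ is the product of $Q_D$ over the components $D$ of $R$;
- **(N3)** $E_vQ_R=Q_{R\setminus v}$ for every $v\in s(R)$.

This is the recursive factorization of [7, §3], together with the fact proved there that the kernel of a reachable set does not depend on how the set is reached. That kernel is $Q_R\prod_{v\in R}\mu_v$, so the model does not depend on $\mu$.

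Fix a topological order. If $Q_R>0$, then (N3) gives positive functions for the initial segments $R_{\le v}$ and $R_{<v}$. For a component $D$ of $R$, (N2) and telescoping then give the formula of [14]:
$$Q_D=\prod_{v\in D}Q_{R_{\le v}}/Q_{R_{<v}}.\tag{1}$$
Thus all the $Q_R$ are automatically positive and are rational functions of $p$.

For connected $D$, let $L_D$ be the space of functions of $x_{D^+}$ that are annihilated by $E_v$ for every $v\in s(D)$. Given a family $f=(f_D)$ with $f_D\in L_D$ for each connected $D$, define
$$F_A=\prod_{D\text{ component of }A}f_D,\qquad Q^f_R=\sum_{A\subseteq R}F_A\qquad(A,R\subseteq V).$$
Let $\Theta_G$ be the space of families with $f_D=0$ for all non-intrinsic $D$. Define the polynomial map $\varphi_G(f)=Q_V^f$ on $\Theta_G$. This is a variant of the parametrization in [7]. Note that $\varphi_G(0)=1$.

**Lemma 2.**

1. *For any family $f$, if $Q_V^f>0$, then $Q_V^f\in\mathcal N(H)$ for every ADMG $H\supseteq G$.*
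2. *$\mathcal N(G)$ is the set of positive functions in $\varphi_G(\Theta_G)$.*
3. *There is a rational map $\psi_G$ into $\Theta_G$, defined at all positive functions, such that $\psi_G(\varphi_G(f))=f$ whenever $\varphi_G(f)>0$.*

*Proof.* The functions $Q^f_R$ satisfy (N1) and (N2) for all $R\subseteq V$. Let $v\in s(R)$ and $A\subseteq R$. If $v\notin A$, then $F_A$ does not depend on $x_v$. If $v\in A$, only the factor whose component contains $v$ can depend on $x_v$, and $E_vF_A=0$. So (N3) also holds for all $R$. The three properties, holding for all $R$, persist when edges are added. This proves part 1.

Given $p\in\mathcal N(G)$, put $f_D=0$ for non-intrinsic $D$, and recursively put
$$f_D=Q_D-\sum_{A\subsetneq D}F_A\qquad(D\text{ intrinsic}).\tag{2}$$
We show by induction on size that $Q^f_R=Q_R$ for reachable $R$, and that $f_D\in L_D$. The first claim follows from (N2) if $R$ is disconnected and from (2) if it is connected. For the second, $f_D$ depends only on $x_{D^+}$, and for $v\in s(D)$ we have $E_vf_D=Q_{D\setminus v}-Q^f_{D\setminus v}=0$. This proves part 2.

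For part 3, fix a way of reaching each reachable set. For any positive $p$, compute functions $Q_R$ by averaging and by (1), and apply (2). Then project each $f_D$ to $L_D$ using $\prod_{v\in s(D)}(1-E_v)\prod_{v\notin D^+}E_v$. All denominators are positive. If $p=\varphi_G(f)$, this procedure recovers the $Q_R^f$ and hence $f$. ∎

Put $r_G=\varphi_G\circ\psi_G$ and $\kappa_G(p)=p-r_G(p)$. As in [2], identification supplies equations for the model:
$$\mathcal N(G)=\{p>0:\kappa_G(p)=0\}.\tag{3}$$

## 3. Two invariants

Let $U_A$ be the space of functions of $x_A$ annihilated by every $E_v$ with $v\in A$. These spaces are nonzero, and their direct sum is the space of all functions. Moreover, $L_D$ is the sum of the $U_A$ over the sets $A$ carried by $D$. The next lemma is essentially the tangent space computation of [5].

**Lemma 3.** *We have $\ker d\kappa_G(1)=\operatorname{im}d\varphi_G(0)=\bigoplus_{A\in\mathcal S(G)}U_A$. The map $d\psi_G(1)$ sends this space isomorphically onto $\Theta_G$.*

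*Proof.* Since $d\psi_G(1)\,d\varphi_G(0)$ is the identity, $dr_G(1)$ is a projection onto $\operatorname{im}d\varphi_G(0)$. This gives the first equality and the last assertion. The image is the sum of the $L_D$ over intrinsic $D$. For any connected $D$ and any $g\in L_D$, Lemma 2 gives $1+\alpha g\in\mathcal N(G)$ for small $\alpha$, so $g\in\ker d\kappa_G(1)$. Hence the space is the sum of all the $L_D$. ∎

Call $A,B\in\mathcal S(G)$ a *test pair* if there are distinct vertices $u,k$ with
$$\{u,k\}\notin\mathcal S(G),\qquad A\,\triangle\,B\subseteq\{u,k\}\subseteq A\cup B.$$

**Proposition 4.** *Suppose $\mathcal N(G)=\mathcal N(H)$. Then $\mathcal S(G)=\mathcal S(H)$. Moreover, let $A,B$ be a test pair, with any carriers $D,E$ in $G$ and any carriers $D',E'$ in $H$. Then $D,E$ touch in $G$ if and only if $D',E'$ touch in $H$.*

*Proof.* The identity $\kappa_G\circ\varphi_H=0$ holds near $0$. Differentiating and applying Lemma 3 gives $\mathcal S(H)\subseteq\mathcal S(G)$. The reverse inclusion is symmetric.

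Choose $\mu_v$ so that one state has probability $1/3$, and let $g_v$ be the indicator of that state minus $1/3$. Then $E_vg_v=0$ and $g_v^2=\frac29+\frac13g_v$. Put $g_A=\prod_{v\in A}g_v\in U_A$. The product $g_Ag_B$ is a combination, with positive coefficients, of all $g_C$ with $A\triangle B\subseteq C\subseteq A\cup B$. In particular, it has a nonzero component in $U_{\{u,k\}}$. By Lemma 3,
$$d\kappa_G(1)(g_Ag_B)\ne0.\tag{4}$$

Take $f_D=\alpha g_A$ and $f_E=\beta g_B$, adding them if $D=E$, and set all other parameters to zero. By Lemma 2, for small $\alpha,\beta$ the model contains
$$1+\alpha g_A+\beta g_B+\varepsilon\,\alpha\beta\, g_Ag_B,$$
where $\varepsilon=0$ if $D,E$ touch and $\varepsilon=1$ otherwise. Substituting into (3) and taking the mixed derivative at zero gives
$$d^2\kappa_G(1)(g_A,g_B)+\varepsilon\, d\kappa_G(1)(g_Ag_B)=0.$$
The same construction in $H$ gives the same equation, with the value $\varepsilon'$ determined by $D',E'$. By (4), $\varepsilon=\varepsilon'$. ∎

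**Proposition 5.** *If $G\subseteq H$ and $\mathcal S(G)=\mathcal S(H)$, then $\mathcal N(G)=\mathcal N(H)$.*

*Proof.* Lemma 2 gives $\mathcal N(G)\subseteq\mathcal N(H)$. By Lemma 3, $\psi_H\circ\varphi_G$ has an invertible derivative at $0$. So every small $f\in\Theta_H$ equals $\psi_H(p)$ for some $p\in\mathcal N(G)$, and then $\varphi_H(f)=p$. The rational map $\kappa_G\circ\varphi_H$ therefore vanishes on an open set, and hence wherever it is defined. By (3), $\mathcal N(H)\subseteq\mathcal N(G)$. ∎

Write $G\sim H$ for the relation in Theorem 1(d). Proposition 5 proves (d)⇒(a). Since $\mathcal S$ is monotone, the hypotheses of Proposition 5 also imply $G\sim H$.

## 4. Operations that preserve the model

An ADMG is *arid* if every connected set with only one sink is a singleton. An arid graph has no bows. An ADMG is *maximal* if every two-element member of $\mathcal S$ is an adjacent pair. A *MArG* is a maximal arid graph [12]. Adjacent pairs always belong to $\mathcal S$, so equivalent MArGs have the same adjacencies.

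Let $T$ be a module of $j$. A *module move* changes the edges between $T$ and $j$ arbitrarily, subject to leaving $t\to j$, $t\leftrightarrow j$ or both for each $t\in T$. These moves play the role of the mark changes of [16].

**Lemma 6.** *Let a module move at $(j,T)$ turn $G$ into $G'$. Then $G'$ is an ADMG, $T$ is a module of $j$ in $G'$, and $G\sim G'$.*

*If $G$ is a MArG, then so is $G'$, unless $G'$ has a connected set $D\subseteq T\cup\{j\}$ with $|D|\ge2$ and $s(D)=\{j\}$.*

*Proof.* A directed path from $j$ to $T$ would enter $T$ from a parent of $j$, which is impossible. So $G'$ is acyclic. The module conditions do not depend on the types of the edges from $T$ to $j$. Thus the roles of $G$ and $G'$ are symmetric.

Let $D\ni j$ be connected in $G'$. We claim that
$$D\setminus T\text{ is connected in }G,\qquad s_G(D\setminus T)\subseteq s_{G'}(D),\qquad D^+_{G'}\setminus T\subseteq(D\setminus T)^+_G.\tag{5}$$
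Follow a bidirected path in $D$ from a vertex outside $T\cup\{j\}$ to $j$. The vertex just before the first entry into $T\cup\{j\}$ is a sibling of $j$. This proves connectedness. The inclusions hold because every parent of $T$ outside $T$ is a parent of $j$.

Now let $D$ carry $A$ in $G'$. If $j\notin D$, then $D$ carries $A$ in $G$. If $j\in D$, then by (5) the set
$$(D\setminus T)\cup\bigl(A\cap T\cap\mathrm{sib}_G(j)\bigr)$$
carries $A$ in $G$, because the remaining elements of $A\cap T$ are parents of $j$. So every module move preserves $\mathcal S$. In particular this holds for the move that puts a bow between $j$ and every $t\in T$. Its result contains both $G$ and $G'$, so $G\sim G'$.

Suppose $G$ is a MArG. Adjacencies and $\mathcal S$ are unchanged, so $G'$ is maximal. Let $D$ be connected in $G'$, with $|D|\ge2$ and only one sink. Since $G$ is arid, $j\in D$. Then (5) forces $D\setminus T=\{j\}$ and $s_{G'}(D)=\{j\}$. ∎

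It follows that reductions take MArGs to MArGs. So does reversing a covered edge $a\to b$. This consists of two module moves: change $a\to b$ to $a\leftrightarrow b$ using the module $\{a\}$ of $b$, and then to $b\to a$ using the module $\{b\}$ of $a$.

The next lemma refines the projection theorem of [12] to the relation $\sim$.

**Lemma 7.** *$G^\dagger$ is a MArG and $G\sim G^\dagger$.*

*Proof.* Let $\bar G$ be the graph obtained after (P1) and (P2). Add its new edges one at a time. The witness $D$ of each edge remains a witness as other edges are added.

Let $E$ be connected after one addition. Put $E'=E\cup D$ if the new edge is $a\to b$ with $b\in E$, or is $a\leftrightarrow b$ with $a,b\in E$. Otherwise put $E'=E$. Then $E'\supseteq E$ was connected before the addition, and
$$s_{\rm old}(E')\subseteq s_{\rm new}(E),\qquad E^+_{\rm new}\subseteq (E')^+_{\rm old}.$$
Iterating shows that $\mathcal S(\bar G)=\mathcal S(G)$, and that (P1) and (P2) would add nothing further to $\bar G$.

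Suppose $t\to j$ and $t\leftrightarrow j$ in $\bar G$. Apply (P1) to $\{t,j\}$, and (P2) to $\{w,t,j\}$ for each other sibling $w$ of $t$. This shows that $\{t\}$ is a module of $j$. By (5), applied to the trivial move, $t$ can be removed from any carrier containing both $t$ and $j$. Thus minimal carriers contain no bows, and $\mathcal S(G^\dagger)=\mathcal S(\bar G)$. Hence $G\sim\bar G\sim G^\dagger$.

A carrier of $\{a,b\}$ that contains both vertices witnesses (P2). One that contains only one of them witnesses (P1). So $G^\dagger$ is maximal.

Finally, suppose $D$ is connected in $G^\dagger$, with $|D|\ge2$ and $s(D)=\{j\}$. Then $j$ has a sibling $t\in D$, and $t\in\mathrm{pa}(D)$. So $t\to j$ in $\bar G$, and (P3) would have deleted $t\leftrightarrow j$. Thus $G^\dagger$ is arid. ∎

## 5. Module moves connect all equivalent MArGs

### Certificates for bidirected edges

For distinct $u,k$, call $i$ a *pivot* for $\{u,k\}$ if $\{u,k\}\notin\mathcal S$ and $\{u,k,i\}\in\mathcal S$. Every carrier of $\{u,k,i\}$ then has $i$ as a sink, since otherwise it would carry $\{u,k\}$. Equivalent graphs have the same pivots.

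Let $i\leftrightarrow j$. A *certificate* for the ordered pair $(i,j)$ consists of:

- a directed path $j=k_0\to\cdots\to k_m=k$, with $m\ge0$ and $i\leftrightarrow k_l$ for every $l$;
- a vertex $u$ such that $i$ is a pivot for $\{u,k\}$.

Adding the path, or any final segment of it, to a carrier of $\{u,k,i\}$ gives another carrier of that set.

**Lemma 8.** *In a MArG, let $i\leftrightarrow j$, where $i$ is not a descendant of $j$. At least one of the following holds.*

1. *The vertex $i$ lies in a module of $j$ consisting of ancestors of $\{i,j\}$.*
2. *Some child of $j$ is a sibling of $i$.*
3. *The vertex $i$ is a pivot for $\{u,j\}$ for some $u$.*

*Proof.* Start with $T=\{i\}$. Repeatedly add any sibling of $j$ that has a child in $T$, and any parent of $j$ that has a sibling in $T$. By induction on these additions:

- $T\subseteq\mathrm{in}(j)$ consists of ancestors of $\{i,j\}$ and contains no descendant of $j$;
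- $D=T\cup\{j\}$ is connected, with $s(D)\subseteq\{i,j\}$.

If the final set $T$ is a module of $j$, alternative 1 holds. Otherwise there are $t\in T$ and $u\notin\mathrm{in}(j)\cup\{j\}$ with $u\to t$ or $u\leftrightarrow t$.

If $u$ and $j$ are nonadjacent, then $D$ or $D\cup\{u\}$, respectively, carries $\{u,j,i\}$. By maximality, alternative 3 holds.

Otherwise $j\to u$. Since $t$ is not a descendant of $j$, we have $u\leftrightarrow t$. Then $D\cup\{u\}$ is connected, with sinks in $\{i,u\}$. By aridity both $i$ and $u$ are sinks, and by maximality they are adjacent. Hence $i\leftrightarrow u$, and alternative 2 holds. ∎

In a reduced MArG, alternative 1 never occurs. Following alternative 2 until alternative 3 holds therefore produces a certificate for $(i,j)$.

### Matching one sink at a time

**Proposition 9.** *Let $G$ be a reduced MArG, and let $H$ be a MArG with $\mathcal N(H)=\mathcal N(G)$. Then $H$ can be turned into $G$ by module moves through MArGs.*

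*Proof.* Fix a topological order of $G$. All maxima below refer to this order. Let $Z\ne V$ be a final segment, initially empty, such that $G$ and $H$ have the same edges incident to $Z$. In both graphs, $Z$ contains the children of all its vertices. Put $y=\max(V\setminus Z)$.

We modify $H$ by module moves inside $V\setminus Z$ until the edges at $y$ also agree. The proposition then follows by induction. We continue to write $H$ for the modified graph. It remains equivalent to $G$, so Proposition 4 applies throughout.

Call $A\in\mathcal S$ *anchored* if some $G$-carrier of $A$ contains $y$. We use three facts.

**(F1)** *Every $G$-carrier $D$ of $A$ contains $\max A$.* Indeed, $\max D^+$ is a sink of $D$, so it lies in $A$.

**(F2)** *Let $A\subseteq A'$ be members of $\mathcal S$, where $A$ meets $Z\cup\{y\}$ and $A'\setminus A$ avoids $Z$. Then the union of a $G$-carrier of $A$ and a $G$-carrier of $A'$ carries $A'$.* The two carriers intersect by (F1), because $\max A=\max A'$.

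**(F3)** *Let $A,B$ be a test pair with $y\in B\subseteq V\setminus Z$, and choose $H$-carriers for them. If these do not touch, then $A$ is not anchored. If they touch and $B\subseteq A$, then $A$ is anchored.* By (F1), every $G$-carrier of $B$ contains $y$. Now apply Proposition 4. In the second case, the union of $G$-carriers of $A$ and $B$ carries $A$.

**Step 1: obtain certificates in $H$.** Make reductions at $(j,T)$ with $T\cup\{j\}\subseteq V\setminus Z$ for as long as possible. Afterwards:

> (C) If $i\leftrightarrow j$ in $H$, $i\notin Z$, and $i$ is not a descendant of $j$, then $(i,j)$ has a certificate in $H$.

For $j\in Z$, use a certificate from $G$. All its edges are incident to $Z$, so it is valid in $H$. For $j\notin Z$, a module as in Lemma 8(1) would avoid $Z$ and allow another reduction. So (C) follows from Lemma 8 by induction in reverse topological order of $H$.

**Step 2: remove the children of $y$ outside $Z$.** Treat these children $x$ in increasing order along a fixed topological order of $H$. Each edge $y\to x$ will be replaced by $y\leftrightarrow x$.

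When $x$ is treated, the earlier replacements have changed no edge incident to $Z$ or to a descendant of $x$. So (C) still holds whenever $j$ is in $Z$ or is a descendant of $x$.

Let $T$ be the component of $\mathrm{pa}_H(x)$ that contains $y$. Then $T$ avoids $Z$. In $H$, the set $T$ carries itself and $\{x\}$ carries $T\cup\{x\}$.

**Claim.** *$T$ is a module of $x$ in $H$.*

Suppose not. By acyclicity and the definition of $T$, there are $t\in T$ and $w\notin T\cup\{x\}$ in one of the following four configurations in $H$.

*Case 1: $w\to t$, and $w,x$ are nonadjacent.*

Here $w\notin Z$. The test pair $T\cup\{w\}$, $T\cup\{x\}$ has $H$-carriers $T$ and $\{x\}$. These do not touch, since $H$ has no bows. By (F3), $T\cup\{w\}$ is not anchored. This contradicts (F1).

*Case 2: $w\to t$ and $w\leftrightarrow x$.*

Again $w\notin Z$. Take a certificate $(x=k_0\to\cdots\to k_m=k;\ u)$ for $(w,x)$, and an $H$-carrier $D$ of $\{u,k,w\}$ containing its path. Put
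$$B=T\cup\{w\},\qquad A=B\cup\{u,k\}.$$
The test pair $A,B$ has $H$-carriers $D,T$. If these touched, $D\cup T$ would carry $\{u,k\}$, because $w\to t$ and $T\subseteq\mathrm{pa}(x)$. So they do not touch, and $A$ is not anchored.

Let $k_l$ be the last vertex of the path outside $Z$. The test pair $A'=A\cup\{k_l\}$, $B'=B\cup\{k_l\}$ has $H$-carriers $D$ and $\{w,k_0,\dots,k_l\}$, which touch. By (F3), $A'$ has a $G$-carrier $E$ containing $y$.

If $l=m$, then $A'=A$, a contradiction. If $l<m$, the edges incident to $k_{l+1},\dots,k_m\in Z$ are also present in $G$. So $\{u,k,w\}$ has a $G$-carrier $D_0$ containing these vertices. By (F2), $D_0\cup E$ carries $A'$. The vertex $k_l$ has a child in this union, so the union also carries $A$. Thus $A$ is anchored, a contradiction.

*Case 3: $w\leftrightarrow t$ and $x\to w$.*

Take a certificate $(w=k_0\to\cdots\to k_m=k;\ u)$ for $(t,w)$, and an $H$-carrier $D$ of $\{u,k,t\}$ containing its path. Put $A=T\cup\{u,k\}$. In $H$, the set $D\cup T$ carries both $A$ and $A\cup\{x\}$.

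The test pair $A,T$ has the touching $H$-carriers $D\cup T$ and $T$. So $A$ is anchored, and by (F2) so is $A\cup\{x\}$.

The test pair $A\cup\{x\}$, $T\cup\{x\}$ has $H$-carriers $D\cup T$ and $\{x\}$. If these touched, their union would carry $\{u,k\}$, because $T\subseteq\mathrm{pa}(x)$ and $x\to w$. By (F3), $A\cup\{x\}$ is therefore not anchored, a contradiction.

*Case 4: $w\leftrightarrow t$, and $w,x$ are nonadjacent.*

The test pair $T\cup\{w\}$, $T\cup\{x\}$ has $H$-carriers $T\cup\{w\}$ and $\{x\}$. These do not touch, since otherwise their union would carry $\{w,x\}$. So $T\cup\{w\}$ is not anchored, and (F1) forces $w\in Z$.

Let $E$ and $F$ be $G$-carriers of $T\cup\{w\}$ and $T$, respectively. By (F1), $w\in E$. By (F2), $F$ lies inside a $G$-carrier of $T\cup\{x\}$. Proposition 4 therefore gives $E\cap F=\emptyset$.

Take a certificate $(w=k_0\to\cdots\to k_m=k;\ u)$ for $(t,w)$. Its path lies in $Z$, so it is valid in both graphs. Choose carriers $D$ in $H$ and $D_0$ in $G$ of $\{u,k,t\}$ that contain the path. Put $A=T\cup\{u,k\}$.

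The test pair $A,T$ has the touching $H$-carriers $D\cup T$ and $T$. In $G$, the set $D_0\cup E$ carries $A$: it is connected through $w$, and $w$ either equals $k$ or has a child in $D_0$. By Proposition 4, $W=D_0\cup E\cup F$ is connected in $G$. Its sinks lie in $A$.

Every vertex of $T$ lies in $E^+\cap F^+$ and is missing from at least one of $E,F$. It therefore has a child in $W$. So $W$ carries $\{u,k\}$, a contradiction. This proves the claim.

Replacing $y\to x$ by $y\leftrightarrow x$ is thus a module move. Afterwards, $y$ is the only sibling of $x$ in $T$. Also, $y$ has no child in $T\cup\{x\}$, because its earlier children outside $Z$ have already been treated. Any connected subset of $T\cup\{x\}$ that properly contains $\{x\}$ therefore has $y$ as a sink. By Lemma 6, $H$ is still a MArG.

**Step 3: match the edges at $y$.** Now $y$ has no child outside $Z$ in either graph. In $H$, make reductions at $y$ with modules avoiding $Z$ for as long as possible. As in Step 1, in each graph every sibling $i\notin Z$ of $y$ has a certificate for $(i,y)$.

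The two graphs have the same adjacencies. If they differ at $y$, then some $i\notin Z$ has $i\leftrightarrow y$ in one graph, $K$, and $i\to y$ in the other, $K'$. Take a certificate $(y=k_0\to\cdots\to k_m=k;\ u)$ for $(i,y)$ in $K$. The vertices $k_1,\dots,k_m$ lie in $Z$, so their incident edges are the same in $K'$.

Consider the test pair $A=\{u,k,i,y\}$, $B=\{i,y\}$. In $K$, both sets have carriers containing $i$, and these touch.

In $K'$, choose a carrier $D'$ of $\{u,k,i\}$ containing $k_1,\dots,k_m$. It also carries $A$, while $\{y\}$ carries $B$. By Proposition 4, $D'\cup\{y\}$ is connected. In this set $i$ has the child $y$, and $y$ either equals $k$ or has the child $k_1$. So the set carries $\{u,k\}$, a contradiction.

The edges at $y$ therefore agree, which completes the induction. ∎

## 6. Uniqueness of the reduced form

All graphs in the next two lemmas are MArGs. A union of modules of $j$ is a module, so $j$ has a largest module $T_j$. Let $\rho_jG$ be the result of making all edges from $T_j$ to $j$ directed.

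**Lemma 10.** *If $a\in T_b$ and $U$ is a module of $a$, then $U\setminus\{b\}\subseteq T_b$.*

*Proof.* Put $W=T_b\cup(U\setminus\{b\})$. Since $a\in T_b$, we have $U\setminus\{b\}\subseteq\mathrm{in}(a)\setminus\{b\}\subseteq\mathrm{in}(b)$.

Let $u\in U\setminus\{b\}$. Its parents lie in $U\cup\mathrm{pa}(a)$, and $b$ is not among them because $u\in\mathrm{in}(b)$. So they lie in $W\cup\mathrm{pa}(b)$. Its siblings lie in $U\cup\{a\}\cup\mathrm{sib}(a)\subseteq W\cup\{b\}\cup\mathrm{sib}(b)$. Thus $W$ is a module of $b$. ∎

**Lemma 11.** *All reduced graphs obtainable from a MArG $G$ by reductions and covered reversals lie in a single class $\nu(G)$ under covered reversals.*

*Proof.* We use a diamond argument in the style of Newman [9], with induction on the number of bidirected edges. By induction, $\nu$ is defined for every graph obtained from $G$ by a reduction, and further reductions and covered reversals do not change it.

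**(A) All reductions of $G$ lead to the same value of $\nu$.**

A reduction at $j$ can be completed to $\rho_jG$. So it suffices to obtain a common graph from $\rho_aG$ and $\rho_bG$, for $a\ne b$.

First suppose that $a\in T_b$ and $b\in T_a$ do not both hold. We check that $T_a$ remains a module of $a$ in $\rho_bG$.

- If $b\in T_a$, Lemma 10 gives $T_b\subseteq T_a$, so only edges inside $T_a$ change.
- If $a\in T_b$, then $T_a\subseteq T_b$. Afterwards no vertex of $T_a\cup\{a\}$ has $b$ as a sibling, and their parents and other siblings are unchanged.
- If neither holds, the only relevant change is that some vertices of $T_a$ lose the sibling $b$.

Symmetrically, $T_b$ remains a module of $b$ in $\rho_aG$. Directing both sets of edges gives a common graph.

Now suppose $a\in T_b$ and $b\in T_a$. Then $a\leftrightarrow b$, and Lemma 10 gives $T_a\setminus\{b\}=T_b\setminus\{a\}=:U$. Outside $U\cup\{a,b\}$, the vertices $a$ and $b$ have the same parents and the same siblings. In $\rho_bG$, the set $U$ is a module of $a$. After the edges from $U$ to $a$ are directed, $a\to b$ is covered. Reversing it gives the graph obtained symmetrically from $\rho_aG$.

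**(B) Let $G$ be non-reduced, and let $G'$ arise by reversing a covered edge $a\to b$. Then $G'$ is non-reduced, and its reductions lead to the same value of $\nu$ as those of $G$.**

Choose $j$ such that $T_j$ contains a sibling of $j$. We have $j\ne a$, because every sibling of $a$ has the sibling $b\notin\mathrm{in}(a)\cup\{a\}$.

Suppose $j=b$. Let $K$ be the graph with $a\leftrightarrow b$ in place of $a\to b$. Then $\rho_bK=\rho_bG$ and $\rho_aK=\rho_aG'$, and $K$ is in the last situation of (A). The set $U$ contains a sibling of $b$, which is also a sibling of $a$. So $G'$ is non-reduced. The construction in (A) gives a common graph from $\rho_bG$ and $\rho_aG'$.

Suppose $j\notin\{a,b\}$. If $b\in T_j$, then $a\in T_j$ by Lemma 10. If $a\in T_j$ and $b\notin T_j$, then $b\notin\mathrm{in}(j)$, since otherwise $T_j\cup\{b\}$ would be a module. In that case $b$, and hence $a$, has no sibling in $T_j\cup\{j\}$. So $a\to j$, and $T_j\setminus\{a\}$ is a module.

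Thus some module $T$ of $j$ contains a sibling of $j$ and contains both or neither of $a,b$. It is also a module of $j$ in $G'$. Reducing at $(j,T)$ in both graphs gives graphs that still differ by a covered reversal. Together with (A), this proves (B).

If $G$ is reduced, (B) shows that every graph obtained from it by covered reversals is reduced, and these graphs form $\nu(G)$. Otherwise, every sequence from $G$ to a reduced graph begins with some covered reversals followed by a reduction. By (A), (B) and induction, all such sequences end in the same class. ∎

### Proof of Theorem 1

Lemmas 6 and 7 give $G\sim G^\circ$ and $H\sim H^\circ$, and prove (c)⇒(d). Proposition 5 gives (d)⇒(a).

**(a)⇒(c).** Two MArGs related by a module move at $(j,T)$ have the same class $\nu$. Indeed, directing all edges from $T$ to $j$ gives the same graph from both. Proposition 9 therefore gives $\nu(G^\circ)=\nu(H^\circ)$, which is (c).

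**(b)⇔(c).** Both conditions require the same bidirected edges, so assume this. For a MArG $K$, form a DAG $K^*$ from its directed part by adding, for each $c\in V$, a new source $c^*$ with children $\mathrm{sib}(c)$. The unshielded colliders of $K^*$ are:

- $a\to b\leftarrow c$, corresponding to v-structures of the first type;
- $a\to b\leftarrow c^*$, corresponding to v-structures of the second type;
- $c^*\to b\leftarrow d^*$, determined by the bidirected edges.

So (b) says that $(G^\circ)^*$ and $(H^\circ)^*$ have the same skeleton and unshielded colliders. By [3, 15], two DAGs have this property exactly when they are connected by covered reversals. Moreover, the sequence can be chosen to reverse only edges on which the two DAGs differ. No edge at a new source is then reversed, and an edge within $V$ is covered in $K^*$ exactly when it is covered in $K$. This proves the equivalence.

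**Running time.** Consider the largest connected set that contains $b$ and has all its sinks in $\{a,b\}$. To find it, start from $V$ and repeatedly delete sinks outside $\{a,b\}$ and vertices outside the component of $b$. This takes time $O(n^3)$. Doing it for all $a,b$, including $a=b$, computes $G^\dagger$ in time $O(n^5)$.

To find $T_j$, start from $\mathrm{in}(j)$ and repeatedly delete vertices that violate the module conditions. With a queue this takes time $O(n^2)$. There are at most $n^2$ reductions, each found in time $O(n^3)$. Checking (b) takes time $O(n^3)$. ∎

## 7. Consequences

### Unavoidable bidirected edges

A MArG is its own projection, and reductions only remove bidirected edges. By Theorem 1, the bidirected edges of $G^\circ$ are therefore exactly those present in every MArG equivalent to $G$. In particular, $\mathcal N(G)$ is a DAG model if and only if $G^\circ$ has no bidirected edge.

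### DAGs with hidden variables

Consider a DAG with finite observed state spaces and unrestricted hidden variables. Evans [5] proved that its observed model has the same Zariski closure as the nested model of its latent projection. By (3), $\mathcal N(G)$ is the set of positive points of its Zariski closure. Hence two such DAGs impose the same polynomial equality constraints exactly when their latent projections satisfy Theorem 1(b).

### Four vertices

Shpitser et al. [13, §8] report 228 ADMGs on four vertices whose nested and ordinary Markov models have different parameter counts. They conjecture that these form 84 equivalence classes. Consider the following graphs.

| Graph | Directed edges | Bidirected edges | Labellings | Variants |
|---|---|---|---|---|
| $G_1$ | $1\to2\to3\to4$ | $2\leftrightarrow4$ | 24 | 3 |
| $G_2$ | $1\to2\to3\to4,\ 1\to3$ | $2\leftrightarrow4$ | 24 | 5 |
| $G_3$ | $1\to2\to3\to4$ | $1\leftrightarrow3,\ 1\leftrightarrow4$ | 24 | 1 |
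| $G_4$ | $1\to2\to3,\ 2\to4$ | $1\leftrightarrow3,\ 1\leftrightarrow4$ | 12 | 1 |

Each is a reduced MArG with no covered edge. So the 84 labelled graphs are pairwise inequivalent.

The variants consist of the graph itself and the following equivalent graphs, obtained by module moves. In $G_1$, replace $1\to2$ by a bidirected edge or a bow. In $G_2$, do the same to one of $1\to2$ and $1\to3$. This gives $24(3+5+1)+12=228$ graphs.

Each of these graphs has a pair outside $\mathcal S$ that is joined by an inducing path. That pair indexes a parameter of the ordinary model [8] but not of the nested model, so the parameter counts differ. Given the total reported in [13], these are exactly their 228 graphs, and they form 84 classes as conjectured.

The graph $G_2$ also shows why second-order information is needed. It has the same family $\mathcal S$ as the DAG with $1\to3\to4$ and with $1,3,4$ all pointing to $2$: among nonempty sets, only $\{1,4\}$ and $\{1,3,4\}$ are missing. Yet Theorem 1 separates the two graphs. Evans [6] studies such coincidences of tangent spaces.

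### General state spaces

Let each variable take values in a probability space $(\mathcal X_v,\mu_v)$ that has an event of probability strictly between 0 and 1. Let $\mathcal N^\infty(G)$ consist of the densities, bounded away from zero and infinity, that satisfy (N1)–(N3) almost everywhere with bounded $Q_R$.

**Corollary 12.** *$\mathcal N^\infty(G)=\mathcal N^\infty(H)$ if and only if the conditions of Theorem 1 hold.*

*Proof.* The formulas in Lemma 2 apply unchanged, so membership in $\mathcal N^\infty(G)$ means $r_G(p)=p$. Here $r_G$ is a fixed finite expression in arithmetic operations and the operators $E_v$. It is the same for all state spaces, and its denominators are bounded away from zero on each such $p$.

For necessity, split each $\mathcal X_v$ into two events of positive probability, and consider densities that are constant on the resulting cells. This gives (a) for binary variables.

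For sufficiency, (a) implies that on every finite state space
$$r_G(r_H(q))=r_H(q)\quad\text{whenever }q>0\text{ and }r_H(q)>0.\tag{6}$$
Let $p\in\mathcal N^\infty(H)$. Draw $M$ independent points from each $\mu_v$, and regard $p$ as a function on the grid $\{1,\dots,M\}^V$ with the uniform measure.

For any fixed bounded function $h$, Hoeffding's inequality and a union bound show that its grid average over coordinate $v$ converges to $E_vh$ as $M\to\infty$, uniformly on the grid and in probability. By induction on the expressions, the grid versions of $r_H(p)$ and $r_G(r_H(p))$ converge in the same sense to $p$ and $r_G(p)$. The first is positive with probability tending to one, so (6) applies.

Evaluating at the grid point $(1,\dots,1)$, which has law $\mu$, gives $r_G(p)=p$ almost everywhere. The reverse inclusion is symmetric. ∎
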